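\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Os}{\mathcal O}
\newcommand{\Hs}{\mathcal H}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Tr}{Tr}
\begin{document}
\title{Random dipoles do not delocalize a conducting plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conducting plane in an insulator feels the field of randomly placed electric
dipoles, whose potential has correlations decaying as $1/k$. It has been
suggested that these correlations may delocalize electrons in two dimensions.
We prove that they do not. For Poisson dipoles of any density, with moments
having an arbitrarily small Gaussian component, the tight-binding plane is
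exponentially localized at all energies, both spectrally and dynamically. The
proof is nonperturbative and assumes no additional short-range disorder.
\end{abstract}
\maketitle

Flambaum \cite{F} observed that impurities in an insulator act on an embedded
conductor as random dipoles and produce a potential with $1/k$ correlations.
Using the second-order formula for the localization length \cite{IK}, he found
that a chain stays localized. For a plane he guessed that the same correlations
may cause delocalization, which would bear on the transition seen in dilute
electron systems \cite{K}. The later version with Sokolov \cite{FS} gives the
correlator for a film in a slit and leaves this question open. Here we answer
it in the negative.

The closest result is the recent preprint \cite{OAI}. It obtains pure point
spectrum on $\Z^2$ for \emph{independent} potentials, uniform on an interval of
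any width, and its estimates also imply exponential localization \cite{YY}.
Earlier methods, such as \cite{AM}, need strong disorder or extreme energies.
The dipole potential is unbounded, has nonsummable correlations, and is very
smooth in the voids between dipoles, so \cite{OAI} does not apply to it.

We take the general plan from \cite{OAI}, although we rely on none of its
theorems. The plan is to hide some potentials behind absorbing ports in rare
resonant cells, and to close the ports with truncated Cauchy laws. The energy of
the scattering matrix then almost decreases, its limit vanishes by a capacity
and subharmonicity argument, and absorbing buffers turn this into decay. The
identity (\ref{close}) is also in \cite{OAI}; physically, it relates phase
averaging to a voltage probe \cite{B}. The new ingredients are the extraction of
independent variables from the dipole field, a five-site cell, and comparison
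estimates that tolerate arbitrarily large regions without usable randomness.

The plane is $\Z^2\times\{0\}\subset\mathbb R^3$, and $A$ is its adjacency
operator. We consider
\begin{equation}\label{model}
H=A+U,\qquad U(x)=e\sum_j{\bf d}_j\cdot\nabla\frac1{|x-{\bf R}_j|},
\end{equation}
where terms with $|x-{\bf R}_j|\le r_0$ are omitted. The ${\bf R}_j$ form a
Poisson process of density $\rho$ in an insulator that contains a half-space
$z>z_0$. This covers the bulk, surface and slit geometries. The moments are
identically distributed and independent of each other and of the positions. Each
is the sum of a nonzero centered isotropic Gaussian vector and an independent
centered vector, possibly zero, with all moments finite. For isotropic moments
in the bulk, the correlator at distance $k>2r_0$ is $4\pi e^2d^2\rho/3k$, as in
\cite{F}.

\medskip\noindent{\bf Theorem.} {\it Let $\rho>0$, $r_0\ge0$ and $e\ne0$. For
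every bounded interval $I$ there is a nonrandom $\gamma_I>0$ such that, almost
surely, for all sites $x,y$,
\begin{equation}\label{main}
\sup_{|F|\le1}\big|\langle\delta_y,F(H)1_I(H)\delta_x\rangle\big|
\le C_xe^{-\gamma_I|x-y|},
\end{equation}
with finite random $C_x$. The supremum is over Borel functions. In particular,
$H$ has pure point spectrum and a complete set of exponentially decaying
eigenfunctions.}\medskip

Below, lattice distances are $\ell^1$ distances, $B(X,r)$ is the
$r$-neighborhood of $X$, and $\langle x\rangle=1+|x|$. Schatten norms are
denoted by $\|\cdot\|_p$. Constants may depend on the model and on a bounded
energy range, but not on the volume.

We use two standard bounds on a resolvent $G$ with absorbing potential. If only
$V_x$ varies, then $G(x,x)=1/(V_x+m)$ with $\Ima m\le0$, so
\begin{equation}\label{kato}
\int\Ima G(x,x)\,dV_x\le\pi .
\end{equation}
For matrices with $\Ima X\le0$, Lemma 3.1 of \cite{AENSS} gives, with an
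absolute constant,
\begin{equation}\label{weak}
\big|\{t\in\mathbb R:\|M_1(X+t)^{-1}M_2\|_2>s\}\big|\le C\|M_1\|_2\|M_2\|_2/s .
\end{equation}
Hence a block of $G$ on a fixed number of sites with independent Gaussian
potentials of variance at least $\lambda^2$ has norm above $s$ with probability
at most $C/\lambda s$, whatever the other potentials are.

\medskip{\bf Independent part of the dipole field.}
For finitely supported real $c_x$, put
$F({\bf R})=\sum_xc_xz/|x-{\bf R}|^3$, where $z$ is the height of ${\bf R}$.
Given the positions, the vertical Gaussian components of the dipoles above
height $\max(z_0,r_0)$ contribute ${\rm const}\cdot\sum_jF({\bf R}_j)^2$ to the
variance of $\sum_xc_xU(x)$. We bound this sum from below.

Fix a small $\epsilon$. For an integer $a\ge a_0$, take the ball of radius
$\epsilon a$ centered at height $a$ above the site $y$, and put
$n=\lceil a^{6/5}\rceil$. Call the ball \emph{resolved} if, for every harmonic
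polynomial $P$ of degree at most $n$, $\sup|P|$ on the ball is at most $24^n$
times the maximum of $|P|$ over the dipoles in it.

The Remez inequality in three dimensions \cite{BG} states that
$\sup|P|\le(12/\theta)^n\sup_S|P|$ if $S$ fills a fraction $\theta$ of the ball.
So $\{|P|\ge24^{-n}\sup|P|\}$ fills at least half of it. These sets form a class
of Vapnik--Chervonenkis dimension $D\le Cn^2\ll a^3$. The probability that
$N\gg D$ uniform points miss one of them is at most $2(2eN/D)^D2^{-N/4}$
\cite{BEHW}. Thus the ball is unresolved with probability at most $e^{-ca^3}$.

Take the lowest resolved ball above $y$. Let $\omega_y=e^{5n}$, which has all
moments finite, and let $F_y$ be the maximum of $|F|$ over the dipoles in this
ball. We claim that for any $\eta>0$, if $a_0$ is large,
\begin{equation}\label{sample}
|c_y|\le\eta\|c\|_y+\omega_yF_y,\qquad
\|c\|_y=\sum_x|c_x|\langle x-y\rangle^{-3}.
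\end{equation}
Let $y=0$. We may assume $F_0\le e^{-5n}\|c\|_0$, since otherwise the claim is
trivial. On the concentric ball of radius $a/2$, $F$ is harmonic and
$|F|\le Ca\|c\|_0$. Its Taylor polynomial of degree $n$ approximates it on the
resolved ball within $Ca(C\epsilon)^n\|c\|_0$. Hence $|F|\le2e^{-n}\|c\|_0$
there, if $\epsilon$ is small.

On the vertical axis $F=\sum c_xz(x_1^2+x_2^2+z^2)^{-3/2}$. This is analytic for
$\Rea z>0$ and bounded by $C_\delta|1+z|^3\|c\|_0$ for $\Rea z\ge\delta/2$. In
this half-plane the slit $[a-\epsilon a,a+\epsilon a]$ has harmonic measure at
least $c\delta/a$ from $z=\delta$. The two-constants theorem gives
$|F(0,0,\delta)|\le C_\delta e^{-c\delta a^{1/5}}\|c\|_0$. Since
$\delta^2F(0,0,\delta)=c_0+O(\delta^3\|c\|_0)$, we get (\ref{sample}) by taking
$\delta$ small and then $a_0$ large.

The convolution square of $\langle x\rangle^{-3}$ is at most
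$C\langle x\rangle^{-3}$. For small $\eta$ we can therefore iterate
(\ref{sample}). With the Cauchy--Schwarz inequality this gives
$c_x^2\le C\sum_y\langle x-y\rangle^{-3}\omega_y^2F_y^2$. Define
\begin{equation}\label{lam}
\lambda_x^{-2}=C'\sup_y\omega_y^3\langle x-y\rangle^{-1/2}.
\end{equation}
A dipole belongs to at most $Ca^2$ balls of height $a$, so
\[
\sum_x\lambda_x^2c_x^2\le\frac C{C'}\sum_y\frac{F_y^2}{\omega_y}
\le\frac C{C'}\sum_jF({\bf R}_j)^2 .
\]
For large $C'$ the conditional Gaussian covariance thus dominates
${\rm diag}(\lambda_x^2)$. Consequently, in law,
\begin{equation}\label{split}
U(x)=W_x+\lambda_x\xi_x ,
\end{equation}
where the $\xi_x$ are independent standard Gaussians, independent of $W$ and of
the positions. By the Borel--Cantelli lemma,
$\inf_x\langle x\rangle\lambda_x>0$ almost surely. We may replace $\lambda_x$ by
$\min(\lambda_x,\lambda)$ for any $\lambda>0$, changing $W$ accordingly, and we
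do so.

\medskip{\bf Frozen sites.}
Call $x$ \emph{frozen} if $\lambda_x<\lambda$ or $|W_x|>W_0$, and \emph{active}
otherwise. Let $L_{j+1}=L_j^8$. We show that there are an absolute constant
$M_0$ and, for every large $L_0$, nonrandom $\lambda,W_0$ with the following
property. Almost surely there are sets $\D_j\subset\Z^2$ such that
\begin{equation}\label{sparse}
\{\text{frozen sites}\}\subset\bigcup_{j\ge0}B(\D_j,L_j),\qquad
|\D_j\cap B(x,2L_{j+1})|\le M_0\quad\text{for all }x,j,
\end{equation}
and each site lies in only finitely many $B(\D_j,C_1L_j)$, where $C_1=200M_0$.
The argument is a usual one for sparse sets \cite{DRS}.

Put $l_j=L_j/10$. Suppose that a set is covered by the balls $B(y,l_j)$ for
which certain events $E_j(y)$ occur. Suppose that $E_j(y)$ depends on the
independent data within horizontal distance $l_j$ of $y$ and has probability at
most $L_j^{-32}/2$. Call $y$ $j$-bad if $E_j(y)$ occurs, or if $j\ge1$ and
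$B(y,l_j)$ contains 17 $(j-1)$-bad points more than $4l_{j-1}$ apart. Badness
depends on the data within distance $2l_j$. By induction its probability is at
most $L_j^{-32}$, because $(L_j^2L_{j-1}^{-32})^{17}=L_j^{-34}$. This gives the
local finiteness. Let $\D_j$ be a maximal set of points more than $4l_j$ apart,
among the $j$-bad points that are farther than $l_{j+1}$ from all $(j+1)$-bad
points. A ball of radius $l_{j+1}$ contains at most 16 of them. Following bad
points upward to the last level proves the covering in (\ref{sparse}).

We apply this to three sets and unite the resulting covers. For
$\{\lambda_x<\lambda\}$, take $\lambda^{-2}=C'l_0^{1/2}$ and the events
$l_{j-1}<\omega_y^6\le l_j$, $j\ge1$. For large $|U|$, let $U^{(j)}(y)$ come from
the dipoles at distances in $(l_{j-1}/2,l_j/2]$, with $l_{-1}=0$. For $j\ge1$ its
cumulant of order $k\ge2$ is $O(l_{j-1}^{3-2k})$, so its $2k$th moment is
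$O(l_{j-1}^{-k})$. Use the events $|U^{(j)}(y)|>2^{-j}$ for $j\ge1$, and a large
threshold for $j=0$. For large $|\xi_x|$ one level suffices. Since
$|W|\le|U|+\lambda|\xi|$, the claim follows.

From now on we fix $W$, the positions and the $\D_j$. We absorb the energy into
$W$, enlarging $W_0$, and write $V=U-E$. Until the last step we also fix $V$ at
the frozen sites. The estimates are uniform in these values, apart from the null
set on which a principal minor of $A+V$ on frozen sites vanishes. All inverses
below then exist almost surely.

Call $Z_j=B(\D_j,20L_j)$ the \emph{holes} of level $j$. Let $\dist_j$ be the
path distance in which edges touching holes of levels below $j$ have length
zero. Then, with $L_{-1}=0$,
\begin{equation}\label{dist}
\dist_j(x,y)\ge\tfrac12|x-y|-50M_0L_{j-1}.
\end{equation}
Indeed, assume $\dist_j\ge a_j|x-y|-e_j$. Cut a path each time it gets distance
$L_{j+1}$ from the previous cut. A piece meets at most $M_0$ balls of $Z_j$.
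Removing its parts between first entrance and last exit leaves at most $M_0+1$
paths. So the bound holds for $\dist_{j+1}$ with
$e_{j+1}=42M_0L_j+(M_0+1)e_j$ and $a_{j+1}=a_j-e_{j+1}/L_{j+1}$. For large $L_0$
this gives (\ref{dist}).

Define
\[
\psi_j=\big(4L_j-\dist_j(\cdot,\D_j)\big)_+,\qquad\Psi=\sum_j\psi_j .
\]
The support of $\psi_j$ lies in $B(\D_j,10L_j)$. At most one $\psi_j$ changes
across any edge, so $\Psi$ is 1-Lipschitz. Call a site \emph{regular} if no
frozen site lies within distance 10.

An irregular site $x$ satisfies $|x-\D_j|\le2L_j$ for some $j$. For any site with
this property take the largest such $j$. Let $O_t$ be the component of
$\{\dist_j(\cdot,\D_j)\le t\}$ containing $x$, for $3L_j\le t\le4L_j$. It lies in
$Z_j$ and has diameter at most $C_1L_j/2$, and the higher $\psi_i$ are constant
on it and on its boundary. Edges leaving $O_t$ touch no lower hole. Their
endpoints $y$ are therefore regular and satisfy
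\begin{equation}\label{drop}
\Psi(y)\le\Psi(x)-L_j .
\end{equation}
Different integers $t$ give disjoint sets of such edges. Hence one $O_t$ has at
most $CL_j$ of them.

Let $L(x)$ be the largest $L_j$ with $|x-\D_j|\le C_1L_j$, or $L_0$ if there is
none. For a real function $f$, let $\osc(x)$ be its oscillation on
$B(x,C_1L(x))$. In a finite volume $\Lambda$ put
$\Os_p(f)=\sum_{x\in\Lambda}\osc(x)^p$. By (\ref{sparse}),
\begin{equation}\label{mom}
\sum L(x)^4\le CN^2
\end{equation}
over a square of side $N$ on which only levels with $L_j\le N^{1/4}$ occur.

\medskip{\bf Ports.}
On $\Lambda$ consider $G=(A+z)^{-1}$ with $\sigma=-\Ima z\ge0$. Then
$\Ima G=G^*\sigma G$. We regard the absorption at a site as one or several
\emph{ports}. A port of strength $\sigma_a$ at $x$ is a column
$\sqrt{\sigma_a}\,\delta_x$ of a matrix $Y$. The matrix $S=1+2iY^TGY$ is
symmetric and unitary, and $\|Y^TGY\|\le1$. For $p=2,4$ define the energy of a
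port and the total energy by
\[
M_a=\sum_b|S_{ab}|^2|f_a-f_b|^p,\qquad Q_p(f)=\frac12\sum_aM_a .
\]
We write $Q=Q_2$, and $Q(g,f)$ for its bilinear form. The basic potential is
$z_x=V_x-i\tau_x$, with fixed $\tau_x\in[0,1]$ vanishing at frozen sites. These
\emph{probes} stay in place when we replace the rest of $z_x$.

To \emph{close} a port $a$ of strength $\sigma$ at $x$ is to add $v+i\sigma$ to
$z_x$, with $v$ real and random. Write $G(x,x)=1/(m-i\sigma)$ and $u_b=S_{ba}$
for $b\ne a$. By the rank-one formula, the remaining block $\hat S$ becomes
$\hat S+\gamma uu^T$, where
\[
\gamma=\frac{i(v+i\sigma)(m-i\sigma)}{2\sigma(m+v)}=\frac{\zeta}{1-S_{aa}\zeta},
\qquad\zeta=\frac{v+i\sigma}{v-i\sigma}.
\]
Nothing changes if $u=0$. Otherwise, for Cauchy $v$ of width $\sigma$, the phase
$\zeta$ is uniform, so $\E\gamma=0$ and $\E|\gamma|^2=\|u\|^{-2}$. We use two
other laws. A \emph{coarse port} has $\sigma=1$ and $v=\lambda\xi$. A \emph{cell
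port} has $\sigma=K^{-2}$, with $K$ large, and $v$ has density
$\nu_K\propto\chi(v/K)/(v^2+\sigma^2)$. Here $0\le\chi\le1$ is smooth, equals 1
near zero and vanishes outside $[-1,1]$.

Both densities are at most a constant times the Cauchy density, so
$\E|\gamma|^2\le C\|u\|^{-2}$. Put $\mu=\E\gamma$. For a coarse port
$|\mu|\le C$, because $|\E(v+i)/(m+v)|\le C/(1+|m|)$. For a cell port,
subtracting the Cauchy average gives
\begin{equation}\label{mu}
|\mu|\le C|m-i\sigma|\left|\int\frac{(1-\chi(v/K))\,dv}{(v-i\sigma)(v+m)}\right|
\le\frac{C|m-i\sigma|}{K+|m|}\le C .
\end{equation}
For the middle step rescale $v$ by $K$ and subtract $1/(v-i)$, whose Cauchy
transform vanishes. The remainder is $O(\langle v\rangle^{-2})$, with derivative
$O(\langle v\rangle^{-3})$.

Subtract a constant so that $f_a=0$, and regard $f$ as a diagonal matrix.
Unitarity gives $Q=\Tr(f^2-fSfS^*)$, so closing changes $Q$ by
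\begin{equation}\label{close}
-2\Rea\big(\gamma\,u^Tf\hat S^*fu\big)-|\gamma|^2(u^*fu)^2 .
\end{equation}
The mean of this change is at most $2|\mu|M_a$.

We also need a two-sided bound. Let $\Delta_aQ_p$ be the mean decrease of $Q_p$
on closing $a$ alone. For a set $\mathcal C$ of coarse and cell ports, and
bounded real $c_a$,
\begin{equation}\label{two}
\Big|\sum_{a\in\mathcal C}c_a\Delta_aQ_p\Big|
\le C\Big(Q_p\sum_{a\in\mathcal C}M_a\Big)^{1/2}.
\end{equation}
For $p=2$ this follows from (\ref{close}). For $p=4$ put $\partial=[f,\cdot\,]$,
so that $2Q_4=\|\partial^2S\|_2^2$. Let $X$ have the columns $u$ for
$a\in\mathcal C$, with zero diagonal, and zero other columns. Then $\|X\|\le2$
and $\|\partial^2X\|_2^2=\sum_{\mathcal C}M_a$. Integration by parts under the
trace gives $\|\partial X\|_4^2\le3\|X\|\,\|\partial^2X\|_2$. The terms linear in
$\gamma$ add up to the real scalar product of $\partial^2S$ with
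$\partial^2(X\,{\rm diag}(c_a\mu_a)X^T)$, and the Leibniz rule bounds them as
required. The other terms are $O(M_a)$, since
$\|\partial^2(uu^T)\|_2^2\le16\|u\|^2M_a$.

\medskip{\bf Hiding potentials behind ports.}
We now open ports at random, in such a way that closing them restores the true
$V$. Put $w=e^{-\alpha_1\Psi}$ and $w_\varphi=we^{-\varphi}$. Here $\alpha_1$ is
a large constant and $\varphi\ge0$ is 1-Lipschitz.

Mark each regular site independently with probability $sw_\varphi$. At a marked
site replace $V_x$ by $W_x-i$. This is a coarse port. Next toss a fair coin at
every site. A regular site is a \emph{candidate} if it alone shows heads in
$B(x,2)$. The stars $B(x,1)$ of the candidates are disjoint.

For $k\ge k_0$ let $K=2^k$, and let $\beta_K$ be the uniform density on
$K\le|v|\le K+1$. With $\mathcal N_y$ the Gaussian density of $V_y$, put
\[
v_0=\frac1K\sum_{y\sim x}{\rm sgn}\,V_y,\qquad
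\theta_k=q_k\frac{\nu_K(V_x-v_0)}{\mathcal N_x(V_x)}
\prod_{y\sim x}\frac{\beta_K(V_y)}{\mathcal N_y(V_y)},\qquad q_k=e^{-C_2K^2}.
\]
For large $C_2$ we have $\theta_k\le q_k^{1/2}$ and $\sum_k\theta_k\le1/2$. Given
$V$, a candidate with an unmarked star becomes a \emph{cell of type $k$} with
probability $t_k(x)w(x)\theta_k$, where $0\le t_k\le1$. In that case we replace
$V_x$ by $v_0-iK^{-2}$. Given the coins, the marks, the ports and all unreplaced
potentials, the hidden values are independent and have exactly the closing laws
above.

\medskip{\bf Local comparison.}
The closing errors must be bounded by the energy itself. Fix a nonrandom $f$ and
let $s\le1/2$. For active $x$ let $h(x)$ be the expected energy of a unit port at
$x$, obtained by replacing the potential there by $W_x-i$. We begin with three
observations.

(i) A port has total transmission at most 1. We may therefore omit the terms of
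its energy that come from a given set containing it, and replace $f_x$ by
another value from that set. This costs a bounded factor and an additive
$C(\text{oscillation})^p$. What remains is $4\sigma|u(x)|^2$, where
$u(y)=(\sqrt{\sigma_j}\,|f_j-f_x|^{p/2}G(y,j))_j$ is a vector-valued solution
with no sources in that set.

(ii) To \emph{clear} a set $X$ of active sites, close all coarse ports and cells
within distance 3 of it. Then $V_X$ is Gaussian and independent of the rest of
the configuration. Clearing changes the expected energies in (i) by at most a
factor $C^{|X|}$ in either direction.

Indeed, a resolvent entry has the form $(a+b\zeta)/(1-c\zeta)$, $|c|\le1$, in the
phase of a port, and the open port corresponds to $\zeta=0$. So its square
modulus is at most $C$ times its average under either closing law. Conversely,
the law of the cleared configuration is at most $C^{|X|}$ times the original
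law. To see this, fix $V$, switch off the marks near $X$, and refuse the cells
there, including those which the marks had suppressed. Each of these events has
conditional probability at least $1/2$. Both arguments also work with one
prescribed port kept open.

(iii) Let $\Gamma$ be the set of endpoints of the edges leaving a finite set
$O$. Assume that they are active, clear $\Gamma$, and omit the sources in
$O\cup B(\Gamma,3)$. Let $u^0$ be the solution with $O$ deleted and with
potential $W-i$ on $\Gamma\setminus O$. Let $\|u^0\|$ be its norm on
$\Gamma\setminus O$. It does not depend on $V_\Gamma$. For any configuration in
$O\setminus\Gamma$, the resolvent identity gives
\begin{equation}\label{rep}
u(x)=-\sum_{y\in\Gamma}G(x,y)b_y\quad(x\in O),\qquad
|b_y|\le C(1+|\xi_y|)\|u^0\| .
\end{equation}
Use $\sum_x\sigma_x|G(x,y)|^2\le\Ima G(y,y)$ and (\ref{kato}). Any ports placed
in $O\setminus\Gamma$, independently of $V_\Gamma$, then have expected energy at
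most $C|\Gamma|^2\E\|u^0\|^2$, whatever their strengths.

In the other direction, the resolvent defining $u^0$ has norm at most 1 on
$\Gamma\setminus O$. Hence $\|u^0\|\le C\sum_\Gamma(1+|\xi_y|)|u(y)|$ for the
cleared solution $u$. Also $u(y)$ is the value obtained with a unit port at $y$,
multiplied by $1-(\lambda\xi_y+i)G(y,y)$. With conditional probability $1/2$
over $V_\Gamma$, all these factors are bounded by a power of $C|\Gamma|$. By (i)
and (ii),
\begin{equation}\label{UL}
\E\|u^0\|^2\le C^{|\Gamma|}\Big(\sum_{y\in\Gamma}h(y)+(\text{oscillation})^p\Big).
\end{equation}

For regular $x$ we take $O=B(x,3)$, clear $B(x,4)$, and abbreviate
$h^+(x)=\sum_{B(x,4)}h+\osc(x)^p$. The observations give
\begin{equation}\label{upper}
\E[M_a;\ \text{coarse port at }x]\le Csw_\varphi h^+,\qquad
\E[M_a;\ \text{type $k$ at }x]\le Ct_kq_kwh^+ .
\end{equation}
For $p=2$ they give more:
\begin{equation}\label{err}
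\E[\,|\mu|M_a;\ \text{type $k$ at }x]\le CkK^{-3}\,t_kq_kwh^+ .
\end{equation}
To see this, note that the energy $M(\sigma')$ of the same port with strength
$\sigma'$ is proportional to $\sigma'/|m-i\sigma'|^2$. Choose a dyadic
$\sigma'\ge\sigma$ within a factor 2 of $|m-i\sigma|$. Then (\ref{mu}) gives
$|\mu|M_a\le C\sigma M(\sigma')/(K+\sigma')$. Apply (iii) to each $\sigma'$, and
use $\sum_{\sigma'}\sigma/(K+\sigma')\le CkK^{-3}$.

Next we bound the energy of a cell from below. With $x$ deleted, the solution on
its neighbors is $(V+\Sigma)^{-1}J$. The matrix $\Sigma$, of size at most 4, and
the source $J$ do not depend on the potentials in the star, and
$\Ima\Sigma\le0$. Let $u^1=(\Sigma-i)^{-1}J$ be the solution with potential $-i$
on the neighbors. Arguing as in (\ref{rep}), with $O=\{x\}$, we get
$h(x)\le C\E|u^1|^2+C\osc(x)^p$. Also $|u^1|\le|J|$. We claim that
\begin{equation}\label{tail}
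\E[\,|u^1|^2;\ \|\Sigma\|>T]\le\eta(T)h^+(x),\qquad\eta(T)\to0\quad(T\to\infty).
\end{equation}

Apply (\ref{rep}) to $u^1$, with resolvent $G^1$. It suffices to show that
$\E[(1+\xi_y^2)\Ima G^1(y,y);\|\Sigma\|>T]$ is small for $y\in\Gamma$, uniformly
in the configuration outside $B(x,4)$. Put $Z=\det(\Sigma-i)^{-1}$, so that
$\|\Sigma-i\|^{-4}\le|Z|\le\|\Sigma-i\|^{-1}$. As a function of $V_y$, $Z$ is a
ratio of affine functions with the same pole as $G^1(y,y)$. Under the measure
$\Ima G^1(y,y)\,dV_y/\pi$, if this is nonzero, $Z$ is therefore uniform on a
circle. The circle passes through the value $Z_\infty$ obtained by deleting $y$.
The part of it with $|Z|<2/T$ has measure at most $C/(T|Z_\infty|)$. Finally
$1/|Z_\infty|$ is bounded in probability, by (\ref{weak}) applied to the sites
at distance 2 from $x$. This proves (\ref{tail}). With
$\bar h(x)=\min\{h(x),\E[|J|^2;\|\Sigma\|\le T]\}$ we obtain
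\begin{equation}\label{chain}
h(x)\le C\bar h(x)+C\eta(T)h^+(x)+C\osc(x)^p .
\end{equation}

Suppose that $x$ is a cell, $\|\Sigma\|\le T\ll K$ and $\tau_x\le K^{-2}$. Then
$(V+\Sigma)^{-1}=K^{-1}{\rm sgn}\,V+O(TK^{-2})$. With ${\bf1}$ the vector of
ones,
\[
u(x)=-\frac{{\bf1}^T(V+\Sigma)^{-1}J}
{v_0-iK^{-2}-i\tau_x-{\bf1}^T(V+\Sigma)^{-1}{\bf1}} .
\]
By the choice of $v_0$ the denominator is $O(TK^{-2})$. Averaged over the signs,
the squared numerator is at least $c|J|^2K^{-2}$. So the mean energy is at least
$c|J|^2/T^2$, \emph{uniformly in $K$}. If instead $\tau_x>K^{-2}$, the probe
itself has expected energy at least $c\tau_x(h(x)-C\osc(x)^p)$, by the argument
in (ii). In both cases the expected energy at $x$ is at least
$c_Tt_kq_kw(\bar h-C\osc^p)$. Similarly, marks contribute at least
$csw_\varphi(\bar h-C\osc^p)$.

Now sum with weights, and put $\Hs=\sum_{\rm active}w_\varphi h$. For an
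irregular active $x$ of level $j$, use (iii) with the set $O_t$ that has at most
$CL_j$ boundary edges. The loss $e^{CL_j}$ in (\ref{UL}), and the variation of
$e^{-\varphi}$, are outweighed by the factor $e^{-\alpha_1L_j}$ from
(\ref{drop}). A regular site is used by at most $CL_j^2$ sites of level $j$. So,
for large $\alpha_1$, the irregular part of $\Hs$ is at most the regular part
plus $\Os_p$.

Having fixed $\alpha_1$, choose $T$ so large that the $h$ terms in $\eta(T)h^+$
can be absorbed when we sum (\ref{chain}). Then choose $k_0$ large. We obtain
\begin{equation}\label{lower}
q\Hs\le C\big(\E Q_p+\Os_p\big),
\end{equation}
provided that $s\ge q$, or that $t_kq_k\ge qe^{-\varphi}$ everywhere for some
$k$.

\medskip{\bf Removing the ports.}
A \emph{schedule} $(n,n',\varphi)$, with $k_0\le n<n'$, has no marks. It has
$t_k=0$ for $k<n$, $t_k=e^{-\varphi}$ for $n\le k<n'$, and $t_k=1$ for
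$k\ge n'$. The schedule with $\varphi=0$ is \emph{stage} $n$. We prove three
statements.

\smallskip(A) If $q_{n'}\le e^{-\max\varphi}$, and $\osc(x)=0$ wherever
$\varphi(x)>0$, then $\E Q_p(f)\le C_n\Os_p(f)$ for $p=2,4$.

(B) For every schedule and every $f$, $\E Q(f)\le C\Os_2(f)$.

(C) Pass from stage $n$ to $(n,n',\varphi)$, or from there to stage $n'$, by
closing cells. Let $\tilde f$ be 2-Lipschitz, possibly depending on the
configuration at the start of the passage. Then $\E Q(\tilde f)$ increases by at
most $Cn2^{-n}(\Os_2(x_1)+\Os_2(x_2))$, where $x_1,x_2$ are the coordinate
functions.\smallskip

For (A), start with $s=1$ and no cells. Make $f$ constant on each cluster of
sites joined by edges touching holes, using one of its values there, and call
the result $f'$. By (\ref{dist}), $|f-f'|$ and $|\nabla f'|$ are at most $\osc$.
Thus $Q_p(f-f')\le C\Os_p$. The commutator $\partial A=[f',A]$ is supported on
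sites with unit ports, where $G$ is bounded by 1. The formulas
$\partial G=-G(\partial A)G$ and
$\partial^2G=2G(\partial A)G(\partial A)G-G(\partial^2A)G$ give
$Q_p(f')\le C\sum|\nabla f'|^p\le C\Os_p$.

Now make three moves. Lower $s$ to $1/2$. Switch on the cells, multiplying all
$t_k$ by $s'$, which grows from 0 to 1. Finally lower $s$ to 0. Differentiating
the probabilities of marks and cells gives
\[
\frac{d\,\E Q_p}{ds}=\frac1s\,\E\sum_{\rm coarse}\Delta_aQ_p
-\E\sum_{\rm cells}c_a\Delta_aQ_p,\qquad
\frac{d\,\E Q_p}{ds'}=\frac1{s'}\,\E\sum_{\rm cells}\Delta_aQ_p .
\]
The term with $c_a$ arises because removing a mark can release one cell. It is
absent in the first move, and $0\le c_a\le10$ in the third. By (\ref{two}), the
first move changes $\E Q_p$ by a bounded factor. In the other two moves
(\ref{lower}) holds with $q=1/2$ and $q=q_n$, respectively. By (\ref{two}) and
(\ref{upper}), the derivatives are then at most $C_n(\E Q_p+\Os_p)$ times
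$s'^{-1/2}$ and $s^{-1/2}$. Gronwall's inequality proves (A).

For (B) and (C), treat the types in increasing order. Let $t_k$ move from its old
value $t$ to its new value $t'$ as $t'+s(t-t')$, with $s$ decreasing from 1 to 0,
by closing cells at independent times. Type $k+1$ still has a factor at least
$t$. So (\ref{lower}) holds with weight $wt$ and $q=\max(sq_k,q_{k+1})$. By
(\ref{close}) and (\ref{err}), $\log(\E Q+\Os_2)$ increases by at most
\begin{equation}\label{sum}
CkK^{-3}\int_0^1\frac{q_k\,ds}{\max(sq_k,q_{k+1})}\le CkK^{-3}K^2=Ck2^{-k}.
\end{equation}
This is summable. Starting from (A) at stage $k_0$, we get (B). For (C), the
hidden values keep their laws given the whole history of the passage. So
(\ref{close}) applies to $\tilde f$. Since
$M_a(\tilde f)\le C(M_a(x_1)+M_a(x_2))$, its errors are bounded by those just
summed for the coordinates.

\medskip{\bf Vanishing of the conductivity.}
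Consider all systems in which $\Lambda$ is contained in a square of side $N$,
the probes satisfy $\tau_x\le N^{-1/2}$, and (\ref{sparse}) holds using only
levels with $L_j\le N^{1/4}$. The background is arbitrary, with $|W|\le W_0$ at
active sites. Let $\kappa_n$ be the upper limit, as $N\to\infty$, of
$\sup N^{-2}\E Q(x_1)$ at stage $n$. By (\ref{mom}), (B) and (C), the $\kappa_n$
are bounded and converge to some $\kappa$. We show that $\kappa=0$.

Suppose that $\kappa>0$. We choose large parameters in the order $\Theta$, $n$,
$\ell$, $r$, $n'$, $N$, with $r$ one of the scales $L_j$. The symbol $o(1)$
refers to the last three. Put $P=12\Theta^2r$, with $\Theta$ an integer. Take a
system that nearly attains $\kappa_{n'}$. By (C), its energy at stage $n$ is at
least $3\kappa N^2/4$. By (A) with $p=4$, pairs of ports more than $\ell$ apart
carry at most $\kappa N^2/4$ of it.

For a center $c$, let $Y_c$ be the part of $Q(x_1)$ carried by pairs in $B(c,r)$
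at most $\ell$ apart. Then $Y_c\le C\ell^2r^2$ and
$\sum_c\E Y_c\ge\kappa r^2N^2/2$. Discard the centers within distance
$3C_1(P+L_i)$ of a set $\D_i$ with $L_i\ge r$. There are only $o(N^2)$ of them.
Put
\[
g_c(x)=(x_1-c_1)\min\{1,(2-|x-c|/2r)_+\}.
\]
For the remaining centers, (B) and (\ref{mom}) give
$\E Y_c\le\E Q(g_c)\le Cr^2$. So there is $\kappa'>0$, independent of $\Theta$
and $n$, such that some translate of $P\Z^2$ contains at least $\kappa'N^2/P^2$
remaining centers with $\E Y_c\ge\kappa'r^2$. We keep only these.

With probability $1-o(1)$,
\begin{equation}\label{Y}
Y_c\ge\kappa'r^2/2
\end{equation}
for \emph{every} configuration that agrees with stage $n$ on $B(c,r)$. Indeed,
cut this ball from its exterior and divide it by a grid of mesh $\sqrt r$. The
corresponding block of $S$ changes by a matrix of rank $O(r^{3/2})$ and norm at
most 2. So $\sqrt{Y_c}$ changes by $O(\ell r^{3/4})$. After the cutting, $Y_c$ is
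a sum of $O(r)$ terms of size $O(\ell^2r)$, each independent of all but
boundedly many others. Its variance is $O(\ell^4r^3)$, and (\ref{Y}) follows.

Let $\varphi$ be the distance to the complement of the annuli
$r<|x-c|<4\Theta^2r$. We claim that, for the schedule $(n,n',\varphi)$,
\begin{equation}\label{drift}
\sum_c\E|Q(g_c,x_1)|\ge\kappa''N^2 ,
\end{equation}
where $\kappa''>0$ depends on $\Theta$ but not on $n$.

Fix $c$, and let $f$ be $x_1-c_1$ truncated to $[-P,P]$. This truncation is
harmless. Apply (A) with $p=4$ to a function that falls from 1 to 0 between radii
$5\Theta^2r$ and $7\Theta^2r$. The expected transmission from $B(c,4r)$ to
distances beyond $P$ is then at most $C_nP^{-2}$. By the Cauchy--Schwarz
inequality and (B), truncation changes the sum in (\ref{drift}) by at most
$C_nrP^{-2}N^2=o(N^2)$.

Remove the probes in the annulus $2r<|x-c|<3\Theta^2r$, and close the cells
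within distance $r/2$ of it. This changes $\E|Q(g_c,f)|$ by $o(1)$. In fact
$|Q(g_c,f)|\le Cr^3P$, and such cells exist with probability at most
$CP^2(e^{-r/2}+q_{n'}^{1/2})$. The probes change $S$ by a matrix of bounded rank
whose norm tends to zero in probability as $N\to\infty$, by (\ref{weak}). The
ports now form an inner group 1 and an outer group 2.

Let $R$ be the set of active sites with $\Theta r\le|x-c|\le2\Theta r$. Add $t$
to the potential on $R$, keeping $Y$ fixed. The resulting $S(t)$ is unitary for
real $t$ and contractive for $\Ima t<0$. The function
\[
\Phi(t)=\det S(t)\,\Tr\big[g_c\big(f-S(t)^{-1}fS(t)\big)\big]
\]
is analytic and bounded in the lower half-plane. For real $t$ its modulus is
$|Q(g_c,f)|$ in the shifted system.

At $t_0=-i/r$ the ring $R$ carries probes. The matrix $S^0=S(t_0)$ loses the flux
$\G=\Tr(1-S^{0*}S^0)$ to them. Apply (B) to a function equal to 1 on the ring,
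equal to 0 on both groups, and logarithmic in between. This gives
\begin{equation}\label{cap}
\E\G\le C/\log\Theta .
\end{equation}
This is the step that requires two dimensions.

By (\ref{dist}) there is a cutoff $\chi_R$ between the two groups that changes
only across edges of $R$ and has $\|[\chi_R,A]\|\le C/\Theta r$. From
$[\chi_R,G]=-G[\chi_R,A]G$ we get $\|S^0_{21}\|_2\le C\sqrt\G/\Theta$. For small
$\G$, block inversion gives
\[
|\det S^0|\ge\tfrac12,\qquad\|(S^{0\,-1})_{12}\|_2\le C\|S^0_{21}\|_2,\qquad
\|(S^{0\,-1})_{11}-S_{11}^{0*}\|_1\le C\G .
\]
Let $X$ be the energy of $f$ carried by the block $S^0_{11}$. On group 1 we have
$g_c=f$, and on group 2 we have $g_c=0$. So the trace in $\Phi(t_0)$ equals
\[
\Tr_1(f^2-fS_{11}^{0*}fS^0_{11})+O\big(r^2\G+rP\|S^0_{21}\|_2^2\big).
\]
The first term is at least $X$, and the error is $O(r^2\G)$. Choose $\Theta$
large. By (\ref{Y}) and (\ref{cap}), with probability at least $1/2$ we have
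$X\ge\kappa'r^2/2$, $\G\le1$ and $|\Phi(t_0)|\ge X/4$.

Let $\omega$ be the harmonic measure of the real axis from $t_0$. The mean value
property gives $\int\|S(t)-S^0\|_2^2\,d\omega=\G$. On the event just described,
therefore,
\[
\int|\Phi|\,d\omega\le X+CrP\G\le C_\Theta X .
\]
The interval $|t|\le1/r$ has harmonic measure $1/2$. Use the subharmonicity of
$\log|\Phi|$, and Jensen's inequality on this interval and on its complement. We
find $\int_{|t|\le1/r}|\Phi|^{1/2}d\omega\ge c_\Theta r$.

The potentials on $R$ are Gaussian and independent of the rest of the
configuration. Shifting them by $|t|\le1/r$ multiplies their law by a density
with second moment $e^{t^2|R|/\lambda^2}\le C_\Theta$. The Cauchy--Schwarz
inequality gives $\E|\Phi(0)|\ge c_\Theta r^2$, which proves (\ref{drift}).

Now choose, in the schedule $(n,n',\varphi)$ and for small $\alpha$,
\[
\tilde f=x_1-\alpha\sum_cg_c\,{\rm sgn}\,Q(g_c,x_1).
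\]
The sum is $C$-Lipschitz, so its expected energy is at most $CN^2$. By
(\ref{drift}),
\[
\E Q(\tilde f)\le\E Q(x_1)-(2\alpha\kappa''-C\alpha^2)N^2 .
\]
At stage $n'$ the functions $\tilde f$ and $x_1$ have the same expected energy
up to $o(N^2)$. Indeed, by (\ref{kato}),
\[
\E Q(\tilde f-x_1)\le Cr^2\sum_x\E\min\{1,\sigma_x\Ima G(x,x)\}
\le Cr^2N^2\big(q_{n'}^{1/2}+N^{-1/2}\big).
\]
Apply (C) to both passages and optimize $\alpha$. We get
$\kappa\le\kappa_n-c\kappa''^2+Cn2^{-n}$, which is false for large $n$. Hence
$\kappa=0$.

Finally let $n'\to\infty$ in (C) at fixed volume, and use the symmetry between
the coordinates. For the true potential, with probes as its only ports, we have
obtained
\begin{equation}\label{zero}
\sup N^{-2}\,\E\big[Q(x_1)+Q(x_2)\big]\to0\qquad(N\to\infty).
\end{equation}

\medskip{\bf Exponential decay.}
Return to an arbitrary finite $\Lambda$. Take $L=L_{j_0-1}^4=L_{j_0}^{1/2}$ and
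$\tau=\alpha_2/L$, choosing first $\alpha_2$ and then $j_0$ large. Fix a site
$y$. Let $\Omega$ consist of $y$ and some active sites, and let $G_\Omega$ have
absorption $\tau$ on $\Omega$. Put
\[
t_\Omega(X,X')=\tau\|1_XG_\Omega1_{X'}\|_2,\qquad
a(c)=\sup_{\Omega,\ X\subset\Omega\cap B(c,L)}\E\,t_\Omega(X,y)^{1/2}\le1 .
\]

Call $c$ \emph{good} if $|c-\D_j|>2L_j$ for all $j\ge j_0$, and then put
$D=\dist_{j_0}(\cdot,B(c,L))$. Otherwise take the largest $j$ with
$|c-\D_j|\le2L_j$. Put $D=\dist_j(\cdot,\D_j)-3L_j+L$ on $O_{4L_j}$, and
$D=\infty$ elsewhere. Let $R$ consist of the active sites with $L\le D\le5L$. For
good $c$, the set $\{D\le5L\}$ lies in $B(c,12L)$.

Assume $D(y)>5L$ and put $\Omega'=\Omega\cup R$. A cutoff $\chi_R$ that is a
function of $D$ and varies within this range changes only across edges of $R$.
We can take $\|[\chi_R,A]\|\le C/L$, while $\|1_RG_{\Omega'}1_R\|\le1/\tau$. The
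commutator formula gives
\begin{equation}\label{buffer}
t_{\Omega'}(X,y)\le Ct_{\Omega'}(X,R)\,t_{\Omega'}(R,y).
\end{equation}

Let $u=G_{\Omega'}1_X$, and let $u^{\rm in}$ be its analogue in the system
restricted to $D\le3L$. Let $\chi_R$ fall from 1 to 0 between $D=L$ and $D=2L$.
Both $\chi_Ru-u^{\rm in}$ and $(1-\chi_R)u$ are resolvents applied to
$\pm[A,\chi_R]u$. Hence $\|1_R(u-u^{\rm in})\|_2\le(C/\alpha_2)\|1_Ru\|_2$. So
$t_{\Omega'}(X,R)$ is within a factor 2 of its analogue $t^{\rm in}$. In the same
way $t_{\Omega'}(R,y)$ is within a factor 2 of its analogue $t^{\rm out}$ in the
system restricted to $D>3L$. These two variables are independent.

To remove the extra absorption, put $R'=R\setminus\Omega$. Let $G_t$ be
$G_\Omega$ with the potential on $R'$ shifted by a real $t$. The resolvent
identity reads
\[
G_t=G_{\Omega'}-G_{\Omega'}1_{R'}\big[(t+i\tau)-(t+i\tau)^2G_t\big]1_{R'}G_{\Omega'} .
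\]
On $R'$, $G_t$ is the inverse of $t$ plus a fixed matrix with nonpositive
imaginary part. By (\ref{weak}) and (\ref{buffer}), the average of
$(\tau\|1_XG_t\delta_y\|)^{1/2}$ over $|t|\le\tau$ is at most
$C(t^{\rm in}t^{\rm out})^{1/2}$. The Gaussian density of the mean of $V$ on
$R'$ is at most $C(1+\tau|R'|^{1/2})$ times its average over these shifts, as one
sees by shifting toward its center. Therefore
\begin{equation}\label{iter}
\E\,t_\Omega(X,y)^{1/2}\le C(1+\tau|R|^{1/2})\,\E(t^{\rm in})^{1/2}\sum_{c'}a(c'),
\end{equation}
where the balls $B(c',L)$, with $c'\in R$, cover $R$.

For good $c$, a bounded number of balls suffices and $\tau|R|^{1/2}\le C\alpha_2$.
Moreover (\ref{zero}) applies to the inner system, with $N=25L$, and gives
$\E(t^{\rm in})^2\to0$ as $j_0\to\infty$. For other $c$, the prefactor and the
number of balls are at most $L_j^C$. In this case $|c-c'|\le C_1L_j$ and
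$\Psi(c')\le\Psi(c)-L_j/2$.

Compare $a$ with
\[
a_*(c)=\exp\big[\big(\Psi(c)-|c-y|/4C_1\big)/L\big].
\]
For good $c$ we have $a_*(c')\le Ca_*(c)$. For other $c$ we have
$a_*(c')\le e^{-L_j/4L}a_*(c)$, with $L_j/L\ge L_j^{1/2}$. For large $j_0$,
(\ref{iter}) thus gives $a(c)/a_*(c)\le\frac12\max(a/a_*)$ whenever $D(y)>5L$. If
$D(y)\le5L$, then $a_*(c)$ is bounded below by a constant. Hence $a\le Ca_*$.

Now let $x\ne y$ be active, take $\Omega=\{x,y\}$, and let $g$ be the block of
$G=(A+V)^{-1}$ on $\Omega$. Inversion of $2\times2$ matrices gives
$G(x,y)=G_\Omega(x,y)\det(1-i\tau g)$. Average over the frozen sites as well, and
use (\ref{weak}), $\lambda_y\ge c/\langle y\rangle$ and H\"older's inequality.
For $s=1/16$, uniformly in $\Lambda$ and in bounded $E$,
\begin{equation}\label{frac}
\E\big[\,|(H_\Lambda-E)^{-1}(x,y)|^s\ \big|\ W,\{{\bf R}_j\}\big]
\le C_xe^{-\gamma'|x-y|},
\end{equation}
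with nonrandom $\gamma'>0$. The argument gives this even with $s=1/8$. A frozen
$x$ is reduced to active ones by the resolvent identity across the boundary of
its set $O_t$, followed by the Cauchy--Schwarz inequality.

The last step is standard \cite{A}. Change $V_x$ by $v$, and let $\psi$ run over
the eigenfunctions in the cyclic subspace of $\delta_x$ with energies in $I$.
Spectral averaging gives
\[
\int\frac{dv}{|v|^s}\sum_\psi|\psi(x)|^{2-s}|\psi(y)|^s=\int_I|G(x,y;E)|^s\,dE .
\]
Average over the Gaussian $V_x$ and use H\"older's inequality. The conditional
mean of $\sum_\psi|\psi(x)\psi(y)|$ then decays exponentially, by (\ref{frac}).
Strong resolvent convergence and Fatou's lemma carry this to infinite volume,
for open $I$. The Borel--Cantelli lemma gives (\ref{main}). Taking
$F(H)=e^{-itH}$ shows that no wave packet with bounded energy escapes, so the
spectrum is pure point. Taking the indicator of an eigenvalue gives the decay of
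the eigenfunctions. This proves the theorem.

Thus the dipole correlations cannot explain a conducting phase of noninteracting
electrons in the model (\ref{model}), at any density or strength of the dipoles.
The proof gives no useful estimate of the localization length $1/\gamma_I$, which
may be enormous at weak disorder. It also uses the Gaussian component of the
moments, so dipoles of exactly fixed magnitude are not covered.

\begin{thebibliography}{99}
\bibitem{F} V. V. Flambaum, cond-mat/9901020.
\bibitem{IK} F. M. Izrailev and A. A. Krokhin, Phys. Rev. Lett. {\bf 82}, 4062 (1999).
\bibitem{K} S. V. Kravchenko {\it et al.}, Phys. Rev. Lett. {\bf 77}, 4938 (1996).
\bibitem{FS} V. V. Flambaum and V. V. Sokolov, cond-mat/9904013.
\bibitem{OAI} OpenAI, {\it Pure-Point Spectrum for the Two-Dimensional Anderson
Model at Every Positive Disorder}, preprint (September 2026), github.com/openai/math.
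\bibitem{YY} F. Yang and J. Yin, arXiv:2612.36895, Introduction.
\bibitem{AM} M. Aizenman and S. Molchanov, Commun. Math. Phys. {\bf 157}, 245 (1993).
\bibitem{B} M. B\"uttiker, Phys. Rev. B {\bf 33}, 3020 (1986); S. Pilgram,
P. Samuelsson, H. F\"orster and M. B\"uttiker, cond-mat/0512276.
\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker and G. Stolz,
Invent. Math. {\bf 163}, 343 (2006).
\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, Math. USSR Izv. {\bf 7}, 345 (1973).
\bibitem{BEHW} A. Blumer, A. Ehrenfeucht, D. Haussler and M. K. Warmuth,
J. ACM {\bf 36}, 929 (1989).
\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, J. Comput. Syst. Sci.
{\bf 78}, 731 (2012).
\bibitem{A} M. Aizenman, Rev. Math. Phys. {\bf 6}, 1163 (1994).
\end{thebibliography}
\end{document}
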